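\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm, enumitem, stmaryrd}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\title{Combinatorial lines over four letters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand*{\eqdef}{\stackrel{\text{\tiny{def}}}{=}}
\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\norm}[1]{\lVert #1\rVert}
\newcommand*{\sub}[1]{\llbracket #1\rrbracket}
\newcommand*{\veps}{\varepsilon}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\en}{\mathcal{E}}
\DeclareMathOperator{\HJ}{HJ}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\maketitle

\begin{abstract}
We prove that every $r$-coloring of $[4]^n$ has a monochromatic combinatorial line once $n$ is four-fold exponential in $r$. The earlier bounds on this Hales--Jewett number were towers whose height grows with $r$.

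We also prove that a dense subset of $[3]^n$ contains a $d$-dimensional subcube once $n$ is four-fold exponential in $d$. Both results come from a single statement: a subset of $[3]^n$ of density $\delta$ contains a $\delta^4/2$ fraction of the lines in one direction of some subcube of dimension $n^{c(\delta)}$.
\end{abstract}

\section{Statement of results}
\paragraph{Hales--Jewett numbers.}
An \emph{$m$-parameter word} over an alphabet $\Sigma$ is a word over $\Sigma\cup\{*_1,\dotsc,*_m\}$ in which every $*_i$ appears. If $p$ is such a word and $z$ is any word of length $m$, then $p\sub{z}$ is the result of substituting $z_i$ for $*_i$ throughout. When $p$ has length $n$ and $\Sigma=[k]$, the set $\{p\sub{z}:z\in[k]^m\}$ is an \emph{$m$-subcube} of $[k]^n$. We identify it with $[k]^m$ by means of $z\mapsto p\sub z$. A \emph{line} is a $1$-subcube. Hales and Jewett \cite{hj} proved that, for $n$ large, every $r$-coloring of $[k]^n$ has a monochromatic line. The least such $n$ is denoted by $\HJ(k,r)$.

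These numbers are a bottleneck for quantitative Ramsey theory on cubes. For example, Bukh and Sevekari \cite{bs} showed that every linear ordering of a large cube $[k]^n$ restricts, on some $d$-subcube, to one of finitely many orderings described by trees, and they left the bounds open. In each of their orderings of $[k]^d$, the $2^{d-1}$ lines $u*_1$, with $u$ made of the least and the greatest letter, lie in disjoint intervals. Sorting words by color, we see that any bound in their theorem is also a bound on $\HJ(k,2^{d-1})$.

It is easy to see that $\HJ(2,r)=r$, and Conlon \cite{conlon} proved that $\HJ(3,r)$ is at most doubly exponential in~$r$. For four letters, Shelah's argument \cite{shelah} gives a tower of height about $\HJ(3,r)$. Combining color focusing with the density theorem of Bhangale, Khot, Liu and Minzer \cite{bklm} lowers the height to $O(r)$. Good bounds are known for two colors \cite{lavrov,mouhib}, but to our knowledge no tower of bounded height was known to bound $\HJ(4,r)$; see \cite{mouhib} for a recent account. Our main result gives such a bound. Here and below, $C$ stands for an absolute constant, which may differ from one statement to the next.

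\begin{theorem}\label{thm:four}
For every $r\geq 2$ we have $\HJ(4,r)\leq 2^{2^{2^{2^{Cr}}}}$.
\end{theorem}

\paragraph{Subcubes in dense sets.}
By the theorem of Furstenberg and Katznelson \cite{fk}, a dense subset of $[3]^n$ contains a line, and therefore contains a $d$-subcube, when $n$ is large. For lines, Polymath \cite{polymath} gave a tower-type bound, and \cite{bklm} gave a bound that is four-fold exponential in the reciprocal of the density. The usual passage from lines to $d$-subcubes applies such a bound $d$ times, and so produces a tower whose height grows with~$d$. This too can be avoided.

\begin{theorem}\label{thm:density}
If $d\geq 1$ and $n\geq 2^{2^{(2/\delta)^{C4^d}}}$, then every subset of $[3]^n$ of density at least $\delta$ contains a $d$-subcube.
\end{theorem}

\paragraph{Popular lines.}
The two towers have the same source. Having found one line, we must continue inside the set of its translates, and that set is only known to have a tiny density. We show that its density can be kept polynomial, at the price of passing to a subcube of polynomial dimension.

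\begin{theorem}\label{thm:popular}
Let $0<\delta\leq 1$, $m\geq 2$ and $n\geq m^{2^{(2/\delta)^C}}$. For every $A\subseteq[3]^n$ of density at least $\delta$ there is an $(m+1)$-parameter word $p$ of length $n$ over $[3]$ such that the set
\[
  \bigl\{z\in[3]^m : p\sub{1z},\,p\sub{2z},\,p\sub{3z}\in A\bigr\}
\]
has density at least $\delta^4/2$ in $[3]^m$.
\end{theorem}

The first two theorems follow quickly.

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $\delta_0\eqdef 1/r$ and $\delta_{i+1}\eqdef\delta_i^4/(2r)$, so that $\delta_r\geq (2r)^{-4^{r+1}}$. With $C$ as in Theorem~\ref{thm:popular}, put $D\eqdef\lceil 2^{(2/\delta_r)^C}\rceil$, $m_i\eqdef 2^{D^{r-i}}$ and $n\eqdef m_0$. Since $\log_2\log_2 n=r\log_2 D=2^{2^{O(r)}}$, it suffices to find a monochromatic line in a given coloring $\chi\colon[4]^n\to[r]$.

For $i=0,\dotsc,r$ we construct an $(i+m_i)$-parameter word $p_i$, a set $A_i\subseteq[3]^{m_i}$ of density at least $\delta_i$, and a color $c_i$, such that
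\begin{equation}\label{eq:focus}
 \chi\bigl(p_i\sub{4^j u z}\bigr)=c_j\qquad\text{for all }0\leq j\leq i,\ u\in[3]^{i-j},\ z\in A_i .
\end{equation}
Here $4^j$ is the letter $4$ repeated $j$ times. Take $p_0=*_1\dotsb *_n$, and let $A_0$ be the largest color class of $[3]^n$. Given $p_i$ and $A_i$, Theorem~\ref{thm:popular} supplies an $(m_{i+1}+1)$-parameter word $q$ and a set $A'\subseteq[3]^{m_{i+1}}$ of density at least $\delta_i^4/2$ such that $q\sub{az}\in A_i$ for all $a\in[3]$ and $z\in A'$. Define $p_{i+1}$ by $p_{i+1}\sub{vaz}=p_i\sub{v\,q\sub{az}}$, where $v$ has length $i$ and $a$ is a single letter. Let $A_{i+1}$ be the largest color class of $A'$ under $z\mapsto\chi(p_{i+1}\sub{4^{i+1}z})$, and let $c_{i+1}$ be its color. Then \eqref{eq:focus} holds for $i+1$.

Choose $j<l$ with $c_j=c_l$, and choose $z\in A_r$. By \eqref{eq:focus}, the word $p_r\sub{4^j a^{l-j}1^{r-l}z}$ has color $c_j$ for $a\in[3]$ and color $c_l$ for $a=4$. These four words form a monochromatic line.
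\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Run the same construction for $d$ steps, starting from the given set $A_0$ and taking $A_{i+1}=A'$. The densities stay above $(\delta/2)^{4^d}$, so the bound on $n$ is sufficient when $C$ is large. For any $z\in A_d$, the subcube $\{p_d\sub{uz}:u\in[3]^d\}$ lies in~$A_0$.
\end{proof}

\paragraph{Related ideas.}
The step from three letters to four is classical color focusing. Jaber, Liu, Lovett, Ostuni and Sawhney \cite{jllos} used the analogous step, following Graham and Solymosi \cite{gs}, to pass from their quasipolynomial corners theorem to a coloring theorem for three-dimensional corners.

The proof of Theorem~\ref{thm:popular} is self-contained, but borrows several ideas. The exponent $4$ comes from an inequality of Chu \cite{chu}, as it does in Mandache's theorem on popular corners \cite{mandache}. The energy increment is that of Frieze and Kannan \cite{frieze_kannan}. Changes of measure on random subcubes, and functions that depend only on the positions of one letter, are central to \cite{polymath}. Shkredov \cite{shkredov} (for corners) and the authors of \cite{bklm} (for lines) make such functions pseudorandom by passing to a large substructure, in the latter case through inverse theorems and Dirichlet's principle. In place of that step we prove a Bogolyubov-type statement, Proposition~\ref{prop:imitate}, by a short spectral argument.

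\paragraph{Paper organization.}
Section~\ref{sec:random} collects simple facts about overwriting random positions of a random word. In Section~\ref{sec:imitate} we construct random subcubes whose lines cannot be told from single points by looking at each letter separately. Section~\ref{sec:popular} uses them to prove Theorem~\ref{thm:popular}, and Section~\ref{sec:open} lists open problems.

\section{Random subcubes}\label{sec:random}
Two random variables $\xi,\xi'$ are \emph{$\eta$-close} if $\abs{\E h(\xi)-\E h(\xi')}\leq\eta$ for every function $h$ with values in $[-1,1]$. We write $x[i\gets c]$ for the word $x$ with the letter $c$ written in position $i$, and $x^{-1}(c)$ for the set of positions of $c$ in~$x$. A \emph{$\gamma$-random subset} contains each element independently with probability $\gamma$.

Throughout this section, $x$ is a random word of length $n$ whose letters are independent and identically distributed. A letter is \emph{common} if it has probability at least~$\gamma$, and $h$ is any function from words to $[-1,1]$.

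\begin{lemma}\label{lem:overwrite}
Let $c_1,\dotsc,c_L$ be common letters, and let $i_1,\dotsc,i_L$ be independent uniform elements of $[n]$. Then
\[
 \E_{i_1,\dotsc,i_L}\bigl\lvert \E_x h\bigl(x[i_1\gets c_1]\dotsb[i_L\gets c_L]\bigr)-\E_x h(x)\bigr\rvert\leq L/\sqrt{\gamma n}.
\]
\end{lemma}
\begin{proof}
Suppose first that $L=1$, and let $\pi\geq\gamma$ be the probability of $c_1$. The variables $\xi_i\eqdef\mathbf 1[x_i=c_1]/\pi-1$ are orthogonal, they satisfy $\E\xi_i^2\leq 1/\gamma$, and $\E h(x[i\gets c_1])-\E h(x)=\E h(x)\xi_i$. Bessel's inequality gives $\sum_i(\E h(x)\xi_i)^2\leq 1/\gamma$, and the Cauchy--Schwarz inequality completes this case.

In general, put $h_t(x)\eqdef h(x[i_{t+1}\gets c_{t+1}]\dotsb[i_L\gets c_L])$. This function does not depend on $i_t$, and $h_{t-1}(x)=h_t(x[i_t\gets c_t])$. Apply the case $L=1$ to each $h_t$ and add up the errors.
\end{proof}

\begin{lemma}\label{lem:subcube}
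Suppose the letters $1,2,3$ are common, and $m\leq n$. There is a random $m$-parameter word $p$, over the alphabet of $x$, such that $p\sub z$ is $(m/\sqrt{\gamma n}+m^2/n)$-close to $x$ for every $z\in[3]^m$.
\end{lemma}
\begin{proof}
Take $p=x[i_1\gets *_1]\dotsb[i_m\gets *_m]$ and use Lemma~\ref{lem:overwrite}. With probability at most $m^2/(2n)$ the positions are not distinct, and we then let $p$ be any $m$-parameter word.
\end{proof}

We also need a version in which the number of overwritten positions is chosen adaptively. A \emph{list} is a sequence of $L$ independent uniform elements of $[n]$.

\begin{lemma}\label{lem:lists}
Take $m$ lists, independent of each other and of $x$. For each $t\in[m]$, let $c_t,c_t'$ be fixed common letters, and let $0\leq a_t\leq b_t\leq L$ be integers determined by the $t$-th list. Obtain $x'$ from $x$ by writing, for $t=1,\dotsc,m$ in turn, the letter $c_t$ in the first $a_t$ positions on the $t$-th list and $c_t'$ in the next $b_t-a_t$ positions. Then
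\[
 \E_{\mathrm{lists}}\bigl\lvert\E_x h(x')-\E_x h(x)\bigr\rvert\leq 4mL^3/\sqrt{\gamma n}.
\]
\end{lemma}
\begin{proof}
For $m=1$, bound the absolute value by its sum over the at most $4L^2$ possible pairs $(a_1,b_1)$, and apply Lemma~\ref{lem:overwrite} to each term. For larger $m$, treat one list at a time as in the proof of that lemma.
\end{proof}

\section{Lines that imitate points}\label{sec:imitate}
A \emph{$K$-labeling} of $[3]^n$ is a triple $G=(G_1,G_2,G_3)$ of maps from the subsets of $[n]$ to $[K]$. It assigns to every word $x\in\{1,2,3,*\}^n$ the label
\[
 G(x)\eqdef\bigl(G_1(x^{-1}(1)),\,G_2(x^{-1}(2)),\,G_3(x^{-1}(3))\bigr).
\]
Words that contain $*$ describe lines, so both points and lines receive labels. If $p$ is an $m$-parameter word over $[3]$, the positions of a letter in $p\sub z$ are determined by its positions in $z$. Hence there is a $K$-labeling $G^p$ of $[3]^m$ with $G^p(z)=G(p\sub z)$ for all $z\in\{1,2,3,*\}^m$.

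Let $x$ be a random element of $[3]^n$. We say that a random $m$-parameter word $p$ over $[3]$ \emph{$\veps$-imitates} $(x,G)$ if
\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} $p\sub z$ is $\veps$-close to $x$ for every $z\in[3]^m$, and
\item\label{I2} $G(p\sub z)$ is $\veps$-close to $G(x)$ for every $z\in\{1,2,3,*\}^m$.
\end{enumerate}

\begin{proposition}\label{prop:imitate}
Let $K,m\geq 2$, $0<\veps\leq 1/2$ and $n\geq m^{(K/\veps)^C}$. Let $x$ be uniform in $[3]^n$. For every $K$-labeling $G$, some random $m$-parameter word $\veps$-imitates $(x,G)$.
\end{proposition}

It is easier to work with a distribution in which the letter $1$ is rare.

\begin{lemma}\label{lem:sparse}
Let $K,m\geq2$ and $0<\veps\leq 1/2$. There are $\ell\leq m^{(K/\veps)^C}$ and a random word $w\in[3]^\ell$ with the following property: for every $K$-labeling $G$ of $[3]^\ell$, some random $m$-parameter word $\veps$-imitates $(w,G)$.
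\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:imitate}]
Take $\ell$ and $w$ from Lemma~\ref{lem:sparse}, with $\veps/2$ in place of $\veps$. We may assume that $n\geq(10\ell/\veps)^2$. Lemma~\ref{lem:subcube} then gives a random $\ell$-parameter word $q$, independent of $w$, such that $q\sub w$ is $\veps/2$-close to~$x$. For each value of $q$, let $p$ be a random word that $\veps/2$-imitates $(w,G^q)$. Then $q\sub p$ $\veps$-imitates $(x,G)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Set
\[
 \rho\eqdef\Bigl(\frac{\veps}{8K^3}\Bigr)^8,\qquad \zeta\eqdef\frac{\rho^6}{m},\qquad L\eqdef\Bigl\lceil\frac{2}{\rho\zeta}\Bigr\rceil^{\lceil 4K/\rho^4\rceil}.
\]
Note that $K$, $m$ and $\rho^{-7}$ are at most $L$, and that $L\leq m^{(K/\veps)^{O(1)}}$. Let $\ell$ be a large fixed power of $L$, and put $\beta\eqdef\ell^{-2/3}$. Call a quantity \emph{negligible} if its absolute value is at most $L^{O(1)}\ell^{-\Omega(1)}$, with absolute implied constants. We choose the power so large that all negligible quantities below are at most $1/L$.

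The letters $U,U',V,V'$ denote independent $\beta$-random subsets of $[\ell]$. Norms and inner products of functions on subsets are taken with respect to the law of $U$. For such a function $e$ and a set $B$, put $e_B(U)\eqdef e(U\cup B)$.

Take $m$ independent lists of $L$ elements of $[\ell]$, and let $B_t(a)$ be the set of the first $a$ entries of the $t$-th list. Regard $U$ as a word over $\{0,1\}$. Since $(\beta\ell)^{-1/2}=\ell^{-1/6}$, Lemma~\ref{lem:lists} shows the following. If $h$ is a fixed function bounded by $\rho^{-O(1)}$, and $D=\bigcup_tB_t(d_t)$ with each $d_t$ determined by the $t$-th list, then
\begin{equation}\label{eq:shift}
 \E_{\mathrm{lists}}\bigl\lvert\E_Uh(U\cup D)-\E_Uh(U)\bigr\rvert\quad\text{is negligible.}
\end{equation}

For each $c\in[K]$, let $g$ be the indicator function of $G_1=c$, and consider the self-adjoint operator
\[
 (M\phi)(U)\eqdef\E_V\, g(U\cup V)\phi(V).
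\]
Fix an orthonormal eigenbasis of $M$, and write $\lambda_e$ for the eigenvalue of a basis element $e$. We have $\sum_e\lambda_e^2=\E g(U\cup V)^2\leq1$. Call $e$ \emph{large} if $\abs{\lambda_e}>\rho$. There are at most $\rho^{-2}$ large $e$, and the sum of $\abs{\lambda_e}$ over them is at most $1/\rho$. A large $e$ satisfies $\norm e_\infty\leq1/\rho$, because $e=Me/\lambda_e$. Let $H$ be the span of the basis elements with $\abs{\lambda_e}>\rho/2$, so that $\dim H\leq4/\rho^2$. All these objects depend on $c$, which we omit from the notation.

We first show that the translates of a large eigenfunction stay near $H$.\smallskip

\textbf{Claim 1:} \textit{If $e$ is large and $B=B_t(a)$ for fixed $t$ and $a$, then $\E\dist(e_B,H)^2$ is negligible.} Fix $U$, and compare the three expressions
\begin{align*}
 (M^2e_B)(U)&=\E_{V,U'}\;g(U\cup V)\,g(V\cup U')\,e(U'\cup B),\\
 &\mathrel{\phantom{=}}\E_{V,U'}\;g(U\cup V\cup B)\,g(V\cup U'\cup B)\,e(U'\cup B),\\
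 \lambda_e^2e_B(U)&=\E_{V,U'}\;g(U\cup V\cup B)\,g(V\cup U')\,e(U').
\end{align*}
The first two differ by a negligible amount in $L^1$ over $B$. To see this, fix $U'$ and apply \eqref{eq:shift} to $V\mapsto g(U\cup V)g(V\cup U')$. The same is true of the last two: fix $V$ and apply \eqref{eq:shift} to $U'\mapsto g(V\cup U')e(U')$. In both cases the remaining factor is bounded by $1/\rho$. So $\E\norm{(M^2-\lambda_e^2)e_B}_1$ is negligible. The function inside the norm is bounded by $2/\rho$, and hence $\E\norm{(M^2-\lambda_e^2)e_B}_2^2$ is negligible too. The claim follows because the eigenvalues of $M^2-\lambda_e^2$ on $H^\perp$ have absolute value at least $3\rho^2/4$.\smallskip

\textbf{Claim 2:} \textit{There are $0\leq a_t<b_t\leq L$, determined by the $t$-th list, such that for every $c$ and every large $e$ the expectation of $\norm{e_{B_t(a_t)}-e_{B_t(b_t)}}_1$ is at most $2\zeta/\rho$ plus a negligible term.} To each $a\in\{0,\dotsc,L\}$ attach the numbers $\langle e_{B_t(a)},e'\rangle$, where $c$ ranges over $[K]$, $e$ over the large eigenfunctions, and $e'$ over the basis of $H$. There are at most $4K/\rho^4$ such numbers, and they lie in $[-1/\rho,1/\rho]$. By the choice of $L$, there are $a_t<b_t$ for which corresponding numbers differ by at most $\zeta$. Since $\dim H\leq 4/\rho^2$, we get
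\[
 \norm{e_{B_t(a_t)}-e_{B_t(b_t)}}_2\leq 2\zeta/\rho+2\sum_{a=0}^L\dist(e_{B_t(a)},H).
\]
The last sum has negligible expectation by Claim~1.\smallskip

We now define $w$ and $p$, using randomness independent of the lists. Let $y$ be uniform in $\{2,3\}^\ell$. Given $y$, let $S$ and $T$ be independent $2\beta$-random subsets of $y^{-1}(2)$ and $y^{-1}(3)$ respectively. Obtain $w$ from $y$ by writing $1$ on $S\cup T$. The letters of $w$ are independent and identically distributed, and each of $1,2,3$ has probability at least $\beta$. Obtain $p$ from $w$ by writing, for each $t$, the letter $1$ on $B_t(a_t)$ and the symbol $*_t$ on $B_t(b_t)\setminus B_t(a_t)$. Call the outcome \emph{bad} if two of the $mL$ list entries coincide or some entry lies in $S\cup T$. This has negligible probability, and in that case we let $p$ be any $m$-parameter word.

By Lemma~\ref{lem:lists}, property \ref{I1} holds with a negligible error. To prove \ref{I2}, fix $z\in\{1,2,3,*\}^m$, and let $z'$ be $z$ with each $*$ changed to $1$. In view of \ref{I1}, it is enough to show that $G(p\sub z)$ and $G(p\sub{z'})$ are $\veps/2$-close. Fix a label $(c_1,c_2,c_3)$, and from now on use the function $g$ and the eigenfunctions that belong to $c=c_1$. Put
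\[
 D\eqdef\bigcup_{t:\,z_t=1}B_t(b_t)\cup\bigcup_{t:\,z_t\neq1}B_t(a_t),
\]
define $D'$ in the same way from $z'$, and let
\[
 \Delta(U,V)\eqdef g(U\cup V\cup D)-g(U\cup V\cup D').
\]
We measure $\Delta$ in the box norm, given by $\norm F_\square^4\eqdef\E F(U,V)F(U,V')F(U',V)F(U',V')$. This is the $\ell^4$ norm of the sequence of singular values of $F$. In particular it satisfies the triangle inequality, and the box norm of $\phi(U)\psi(V)$ is $\norm\phi_2\norm\psi_2$.\smallskip

\textbf{Claim 3:} \textit{$\E_{\mathrm{lists}}\norm\Delta_\square\leq7\rho^{1/2}$.} Let $R(U,V)\eqdef g(U\cup V)-\sum_{e\text{ large}}\lambda_ee(U)e(V)$, and put $R_D(U,V)\eqdef R(U\cup D,V)$. Then
\begin{equation}\label{eq:split}
 \Delta(U,V)=R_D(U,V)-R_{D'}(U,V)+\sum_{e\text{ large}}\lambda_e\,(e_D-e_{D'})(U)\,e(V).
\end{equation}
We have $\norm R_\square^4=\sum_{\abs{\lambda_e}\leq\rho}\lambda_e^4\leq\rho^2$ and $\abs R\leq2\rho^{-3}$. Moreover,
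\[
 \norm{R_D}_\square^4=\E_{V,V'}\bigl(\E_UR(U\cup D,V)R(U\cup D,V')\bigr)^2 .
\]
Applying \eqref{eq:shift} to the inner expectation, we find that $\E\norm{R_D}_\square^4$ exceeds $\norm R_\square^4$ by at most a negligible amount. Hence $\E\norm{R_D}_\square\leq2\rho^{1/2}$, and the same holds for $D'$.

Next, let $e$ be large. We can pass from $D$ to $D'$ in at most $m$ steps, each of which replaces one set $B_t(a_t)$ in the union by $B_t(b_t)$. At such a step, condition on the $t$-th list and apply \eqref{eq:shift}, for the other lists, to the function $\abs{e_{B_t(a_t)}-e_{B_t(b_t)}}$. Together with Claim~2, this shows that the expected $L^1$ change at this step is at most $2\zeta/\rho$ plus a negligible term. Therefore $\E\norm{e_D-e_{D'}}_1\leq3\rho^5$. As $\abs{e_D-e_{D'}}\leq2/\rho$, it follows that $\E\norm{e_D-e_{D'}}_2\leq3\rho^2$. So the sum in \eqref{eq:split} has expected box norm at most $3\rho$, which proves the claim.\smallskip

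Suppose the outcome is not bad. Then the letter $1$ occupies $S\cup T\cup D$ in $p\sub z$ and $S\cup T\cup D'$ in $p\sub{z'}$. The letter $2$ occupies the same set in both words, and this set is determined by $y$, $S$ and the lists. Likewise, the set occupied by $3$ is the same in both words and is determined by $y$, $T$ and the lists. Consequently, up to a negligible error,
\begin{equation}\label{eq:difference}
 \Pr[G(p\sub z)=(c_1,c_2,c_3)]-\Pr[G(p\sub{z'})=(c_1,c_2,c_3)]
\end{equation}
equals $\E\,\Delta(S,T)u(S)v(T)$, where $u$ and $v$ are $\{0,1\}$-valued functions that depend on $y$ and the lists. Given $y$, let $S',T'$ be independent copies of $S,T$. Apply the Cauchy--Schwarz inequality twice with $y$ and the lists fixed, and then Jensen's inequality. This gives
\[
 \bigl(\E\,\Delta(S,T)u(S)v(T)\bigr)^4\leq\E\,\Delta(S,T)\Delta(S,T')\Delta(S',T)\Delta(S',T').
\]

In each of the quadruples $(S,S',T,T')$ and $(U,U',V,V')$, different elements of $[\ell]$ behave independently. An element belongs to a prescribed one of the four sets and to no other with probability $\beta+O(\beta^2)$, and to two or more sets with probability $O(\beta^2)$. So the quadruples are $O(\ell\beta^2)$-close, and $\ell\beta^2=\ell^{-1/3}$ is negligible. Since $\abs\Delta\leq1$, Claim~3 now bounds the right side above by $8\rho^{1/2}$. Thus \eqref{eq:difference} has absolute value at most $2\rho^{1/8}$. Summing over the $K^3$ labels, we conclude that $G(p\sub z)$ and $G(p\sub{z'})$ are $\veps/4$-close.
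\end{proof}

\section{The proof of Theorem~\ref{thm:popular}}\label{sec:popular}
Let $A\subseteq[3]^n$ have density $\alpha$ and indicator function $f$, let $G$ be a $K$-labeling, and let $x$ be uniform in $[3]^n$. For $j\in[3]$, let $F_j(x)$ be the conditional expectation of $f(x)$ given the two coordinates of $G(x)$ other than the $j$-th. The \emph{energy} of $(A,G)$ is
\[
 \en\eqdef\sum_{j=1}^3\E F_j(x)^2\in[0,3].
\]
We need two standard facts. First, if $\phi$ is any function of the two coordinates that define $F_j$, then expanding $\E(F_j-\phi)^2\geq0$ gives
\begin{equation}\label{eq:variational}
 \E F_j^2\geq\E(2f\phi-\phi^2),
\end{equation}
with equality for $\phi=F_j$. The second is Chu's inequality \cite{chu},
\begin{equation}\label{eq:chu}
 \E F_1F_2F_3\geq\alpha^4.
\end{equation}
To prove it, write $f=(fF_1F_2F_3)^{1/4}\prod_j(f/F_j)^{1/4}$, where $0/0=0$. Then apply H\"older's inequality, using $f\leq1$ and $\E(f/F_j)\leq1$.

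\begin{lemma}\label{lem:increment}
Let $K,m\geq2$, $0<\veps\leq1/10$ and $n\geq m^{(K/\veps)^C}$, and let $A,G,\alpha,\en$ be as above. Then at least one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item\label{lines} There is an $(m+1)$-parameter word $p$ such that $p\sub{1z},p\sub{2z},p\sub{3z}\in A$ for at least an $\alpha^4-4\veps$ fraction of all $z\in[3]^m$.
\item\label{energy} There are an $m$-subcube and a $2K$-labeling of it such that the density $\alpha'$ and the energy $\en'$ of $A$ in this subcube satisfy
\[
 \alpha'+4\veps\en'\geq\alpha+4\veps\en+\veps^3.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\alpha^4>4\veps$, as otherwise \ref{lines} is trivial. Put $\eta\eqdef\veps^3$, $s\eqdef\lceil(4m/\eta)^6\rceil$ and $\gamma\eqdef s^{-2/3}$. With these values, each of $m/\sqrt{\gamma s}+m^2/s$, $8s\gamma^2$ and $(3\gamma)^s$ is at most $\eta$.

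By Proposition~\ref{prop:imitate}, there is a random $s$-parameter word $p$ that $\eta$-imitates $(x,G)$. Independently of $p$, let $Z\in\{1,2,3,*\}^s$ have independent letters, with each of $1,2,3$ having probability $\gamma$. Let $Z^j$ be $Z$ with each $*$ changed to $j$, and put $x^j\eqdef p\sub{Z^j}$.

The labels $G(x^j)$ and $G(p\sub Z)$ agree outside the $j$-th coordinate. Hence $\prod_jF_j(x^j)$ is a function of $G(p\sub Z)$, and it is the same function that computes $\prod_jF_j(x)$ from $G(x)$. By \ref{I2} and \eqref{eq:chu},
\[
 \E F_1(x^1)F_2(x^2)F_3(x^3)\geq\alpha^4-\eta.
\]
Replace $F_1,F_2,F_3$ by $f$, one at a time. There are two cases.\smallskip

\textit{No replacement changes the expectation by more than $\veps$.} Then $x^1,x^2,x^3\in A$ with probability at least $\alpha^4-3\veps-\eta$. The word $Z$ contains $*$ with probability at least $1-\eta$. Apply Lemma~\ref{lem:subcube} to $Z$ to get a random $m$-parameter word $q$ over $\{1,2,3,*\}$, independent of $p$. For uniform $z\in[3]^m$, the probability that $p\sub{q\sub z}$ contains $*$ and describes a line inside $A$ is at least $\alpha^4-3\veps-3\eta\geq\alpha^4-4\veps>0$. Fix $p$ and $q$ for which this bound holds. Then $p\sub q$ contains $*$, and on regarding $*$ as its first parameter we obtain~\ref{lines}.\smallskip

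\textit{Some replacement changes the expectation by more than $\veps$.} By symmetry, we may assume that
\begin{equation}\label{eq:correlation}
 \sigma\,\E\,(f-F_1)(x^1)\,u(x^2)\,v(x^3)\geq\veps
\end{equation}
for a sign $\sigma$ and some functions $u,v\colon[3]^n\to[0,1]$. The left side is linear in each of $u$ and $v$, so we may take them to be $\{0,1\}$-valued.

Let $Y_j\eqdef Z^{-1}(j)$. The word $x^2$ is determined by $p,Y_1,Y_3$, and $x^3$ is determined by $p,Y_1,Y_2$. We replace $Y_1$ by a $\gamma$-random set $Y\subseteq[s]$ that is independent of everything else. Comparing the laws one position at a time, we see that $(Y,Y_2,Y_3)$ is $8s\gamma^2$-close to $(Y_1,Y_2,Y_3)$. For $S\subseteq[s]$, put $\tilde u(S)\eqdef u(p\sub y)$, where $y$ has $3$ on $S$, has $1$ on $Y\setminus S$, and has $2$ elsewhere. Define $\tilde v(S)$ from $v$ in the same way, with the letters $2$ and $3$ exchanged. For $w\in[3]^s$ let
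\[
 \psi(w)\eqdef\tilde u(w^{-1}(3))\,\tilde v(w^{-1}(2)).
\]
The function $\psi$ depends only on $p$ and $Y$, and \eqref{eq:correlation} implies that
\[
 \sigma\,\E\,(f-F_1)(p\sub{Z^1})\,\psi(Z^1)\geq\veps-\eta .
\]

Apply Lemma~\ref{lem:subcube} to $Z^1$ to get a random $m$-parameter word $q$ over $[3]$, independent of $p$ and~$Y$. Let $z$ be uniform in $[3]^m$, and put $x'\eqdef p\sub{q\sub z}$. Then
\begin{equation}\label{eq:correlation2}
 \sigma\,\E\,(f-F_1)(x')\,\psi(q\sub z)\geq\veps-2\eta,
\end{equation}
and $x'$ is $\eta$-close to $x$ by \ref{I1}.

Consider the random subcube given by $p\sub q$. Label it by $G^{p\sub q}$, and append to the second and third coordinates of the label of $z$ the bits $\tilde v(q\sub z^{-1}(2))$ and $\tilde u(q\sub z^{-1}(3))$, respectively. This is a $2K$-labeling. Let $\alpha'$ and $\en'$ be the resulting density and energy. Since $x'$ is $\eta$-close to $x$, we have $\E\alpha'\geq\alpha-\eta$. To bound $\en'$, apply \eqref{eq:variational} in the subcube, with $\phi=F_j(x')$ for $j=2,3$, and with $\phi=F_1(x')+\sigma\veps\psi(q\sub z)$ for $j=1$. The functions $2fF_j-F_j^2$ take values in $[-1,1]$, so \eqref{eq:correlation2} gives
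\[
 \E\en'\geq(\en-3\eta)+2\veps(\veps-2\eta)-\veps^2\geq\en+\veps^2/2 .
\]
Hence $\E(\alpha'+4\veps\en')\geq\alpha+4\veps\en+\veps^3$, and some choice of $p$, $Y$ and $q$ satisfies~\ref{energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:popular}]
Let $\veps\eqdef\delta^4/200$, $T\eqdef\lceil2/\veps^3\rceil$ and $D\eqdef\lceil(2^{T}/\veps)^C\rceil$, with $C$ as in Lemma~\ref{lem:increment}. Since $D^T\leq2^{(2/\delta)^{O(1)}}$, we may assume that $n\geq m^{D^T}$.

Start with a constant $2$-labeling of $[3]^n$, and apply Lemma~\ref{lem:increment} repeatedly, passing to the new subcube whenever \ref{energy} holds. At the $t$-th application we have a $2^t$-labeling, and we use $m^{D^{T-t}}$ in place of $m$. The quantity $\alpha+4\veps\en$ is initially at least $\delta$, is always less than $2$, and grows by at least $\veps^3$ at each step. So \ref{lines} holds at one of the first $T$ applications. At that moment $\alpha\geq\delta-12\veps$, because $\en\leq3$. Therefore
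\[
 \alpha^4-4\veps\geq\delta^4-52\veps\geq\delta^4/2 .
\]
Composing the parameter words, we obtain the conclusion of the theorem with some $m'\geq m$ in place of~$m$. By averaging, we can fix the last $m'-m$ parameters without decreasing the density.
\end{proof}

\section{Open problems}\label{sec:open}
\begin{itemize}
\item Is $\HJ(5,r)$ bounded by a tower of fixed height? A four-letter version of Theorem~\ref{thm:popular}, with any fixed power of $\delta$ in place of $\delta^4$, would imply this. Our argument does not give it. With four letters each coordinate of a label would depend on the positions of two letters, and we have no substitute for Proposition~\ref{prop:imitate} in that setting.

\item Does the theorem of Bukh and Sevekari on linear orderings of $[3]^n$ hold with $n$ bounded by a tower of fixed height in $d$? Theorem~\ref{thm:density} gives such a bound for monochromatic subcubes. For orderings one also needs to control where each parameter first occurs, which Theorem~\ref{thm:popular} does not do.

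\item Two of the four exponentials in Theorem~\ref{thm:four} come from Theorem~\ref{thm:popular}, and two come from iterating the map $\delta\mapsto\delta^4/(2r)$. It would be interesting to know whether $\HJ(4,r)$, like $\HJ(3,r)$, is at most doubly exponential.
\end{itemize}

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{bklm}
A.~Bhangale, S.~Khot, Y.~P. Liu and D.~Minzer.
Reasonable bounds for combinatorial lines of length three.
arXiv:2411.15137.

\bibitem{bs}
B.~Bukh and A.~Sevekari.
Linear orderings of combinatorial cubes.
arXiv:1906.11866.

\bibitem{chu}
Q.~Chu.
Multiple recurrence for two commuting transformations.
\emph{Ergodic Theory Dynam. Systems}, 31:771--792, 2011.

\bibitem{conlon}
D.~Conlon.
Monochromatic combinatorial lines of length three.
arXiv:1810.09767.

\bibitem{frieze_kannan}
A.~Frieze and R.~Kannan.
Quick approximation to matrices and applications.
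\emph{Combinatorica}, 19:175--220, 1999.

\bibitem{fk}
H.~Furstenberg and Y.~Katznelson.
A density version of the Hales--Jewett theorem.
\emph{J. Anal. Math.}, 57:64--119, 1991.

\bibitem{gs}
R.~Graham and J.~Solymosi.
Monochromatic equilateral right triangles on the integer grid.
In \emph{Topics in Discrete Mathematics}, pages 129--132. Springer, 2006.

\bibitem{hj}
A.~W. Hales and R.~I. Jewett.
Regularity and positional games.
\emph{Trans. Amer. Math. Soc.}, 106:222--229, 1963.

\bibitem{jllos}
M.~Jaber, Y.~P. Liu, S.~Lovett, A.~Ostuni and M.~Sawhney.
Quasipolynomial bounds for the corners theorem.
arXiv:2504.07006.

\bibitem{lavrov}
M.~Lavrov.
An upper bound for the Hales--Jewett number $\HJ(4,2)$.
\emph{SIAM J. Discrete Math.}, 30:1333--1342, 2016.

\bibitem{mandache}
M.~Mandache.
A variant of the Corners theorem.
\emph{Math. Proc. Cambridge Philos. Soc.}, 171:607--621, 2021.

\bibitem{mouhib}
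Y.~Mouhib.
Upper bounds, bracket ceilings, and the four-layer forcing hierarchy for Hales--Jewett numbers.
arXiv:2612.00469.

\bibitem{polymath}
D.~H.~J. Polymath.
A new proof of the density Hales--Jewett theorem.
\emph{Ann. of Math.}, 175:1283--1327, 2012.

\bibitem{shelah}
S.~Shelah.
Primitive recursive bounds for van der Waerden numbers.
\emph{J. Amer. Math. Soc.}, 1:683--697, 1988.

\bibitem{shkredov}
I.~D. Shkredov.
On a generalization of Szemer\'edi's theorem.
\emph{Proc. London Math. Soc.}, 93:723--760, 2006.

\end{thebibliography}
\end{document}
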